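\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}

\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\CM{{\mathcal M}}
\newcommand\CN{{\mathcal N}}
\newcommand\CR{{\mathcal R}}
\newcommand\CS{{\mathcal S}}
\newcommand\CF{{\mathcal F}}
\newcommand\CV{{\mathcal V}}
\newcommand\CW{{\mathcal W}}
\newcommand\fg{{\mathfrak g}}
\newcommand\ep{{\varepsilon}}
\newcommand\one{{\mathbf 1}}
\newcommand\sgn{{\operatorname{sgn}}}
\newcommand\supp{\operatorname{supp}}
\newcommand\up{{\uparrow}}
\newcommand\dn{{\downarrow}}
\newcommand\wht{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Half-integral unitary dual of real classical groups]{The unitary dual of real symplectic and orthogonal groups at half-integral infinitesimal character}
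\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper classifies the irreducible unitary representations with half-integral infinitesimal character of the real symplectic groups and of the orthogonal groups of every signature. No regularity is assumed. The answer is a combinatorial condition on the Langlands parameter. In particular, the good parity part of a unitary representation always lies in an Arthur packet. It follows that the Dirac series of these groups are cohomologically induced from unipotent representations.
\end{abstract}

\maketitle

\section{Introduction}

Parthasarathy's Dirac inequality leads to a classification of the unitary representations of a real reductive group when the infinitesimal character is regular and integral (\cite{VZ}, \cite{Sa}). Vogan's Dirac cohomology singles out the unitary representations for which the inequality is sharp. They are called the \textbf{Dirac series}. By \cite{HP}, their infinitesimal characters have the form $\gamma+\rho_c$, where $\gamma$ is the highest weight of a $\widetilde K$-type.

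For a complex group, such an infinitesimal character is regular and half-integral. Barbasch, Dong and Wong \cite{BDW} described the corresponding part of the unitary dual of the complex classical groups, and deduced the conjectures of \cite{BP} for these groups. For a real classical group, a Dirac series representation can have singular infinitesimal character, and the unitary dual is not known.

Throughout, $G$ is one of
$$
Sp(2n,\bR),\qquad SO(p,q)\ \ (p+q\text{ odd}),\qquad O(p,q)\ \ (p+q\text{ even}).
$$
An infinitesimal character is \textbf{half-integral} if its standard coordinates lie in $\frac12\bZ$. We determine all unitary representations of $G$ with such an infinitesimal character, regular or not.

\subsection{Parameters}\label{sec:par}
The irreducible self-dual representations of the Weil group $W_\bR$ are $\one$, $\sgn$ and $D_a=\operatorname{Ind}(z/|z|)^a$ for $a\ge1$. Put $a(\one)=a(\sgn)=0$ and $a(D_a)=a$. Write $\rho\sim\rho'$ if $\rho'$ occurs in $\rho\otimes D_1$. Thus
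$$\one\sim D_1,\qquad \sgn\sim D_1,\qquad D_a\sim D_{a+1}.$$
A \textbf{vertex} is a pair $v=(\rho,b)$ with $b\ge1$. It lies in \emph{column} $\rho$ and \emph{row} $b$, and it stands for the representation $\bigoplus_{i=1}^b\rho|\cdot|^{(b+1)/2-i}$. Its \emph{type} is orthogonal if $a(\rho)+b$ is odd, and symplectic otherwise. It is \textbf{good} if it has the type of the dual group of $G$, and \textbf{bad} otherwise.

For $w=(\rho,b)$, put $w^\up=(\rho,b+1)$, $w^\dn=(\rho,b-1)$, and
$$
V_w=w^\up+w^\dn,\qquad H_w=\sum_{\rho'\sim\rho}(\rho',b).
$$
Terms in row $0$ are always omitted. The vertices in $V_w$ and $H_w$ are the \emph{vertical} and \emph{horizontal neighbors} of $w$. Vertices $(\rho,b)$ and $(\rho',b\pm1)$ with $\rho\sim\rho'$ are \emph{diagonal} to each other. They have exactly two common neighbors.

An irreducible representation with half-integral infinitesimal character is a Langlands quotient $\pi=L(\phi,\eta)$. The parameter $\phi$ is uniquely a finite sum $\sum\phi(v)v$ with $\phi(v)\in\bZ$. For instance, $\rho|\cdot|^s\oplus\rho|\cdot|^{-s}=(\rho,2s+1)-(\rho,2s-1)$. The datum $\eta$ assigns a sign to each good $\rho$ in the tempered part of $\phi$ (see Section \ref{sec:sig} if $G$ is not quasi-split). We extend $\eta$ arbitrarily to all $\rho$ such that $(\rho,1)$ is good.

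Write $\phi=\phi_{good}+\phi_{bad}$, and call $\pi_0=L(\phi_{good},\eta)$ the \textbf{good part} of $\pi$. We have $\phi=\phi_{good}$ exactly when the infinitesimal character lies in $\rho_\fg+\bZ^n$. A sum $\psi\ge0$ of vertices is the same thing as an Arthur parameter with real infinitesimal character.

\subsection{The unitary dual}
For $w=(\rho,b)$, put
$$
\chi_w(\phi)=\prod_{c\not\equiv b\ (2)}(-1)^{\phi(\rho,c)\min(b,c)}.
$$

\begin{definition}\label{def:pattern}
The vertex $w=(\rho,b)$ is a \textbf{wall} for $(\phi,\eta)$ if
$$
w\text{ is good and }\chi_w(\phi)=1,\qquad\text{or}\qquad w\text{ is bad and }\chi_w(\phi)\prod_{\rho'\sim\rho}\eta(\rho')^b=-1 .
$$
(The last product is $1$ if $b$ is even.) Otherwise $w$ is \textbf{open}. Let $\iota$ be the formal sum of all bad vertices in row $1$, and put
$$
n_v=\tfrac12\left(\phi(v)+\iota(v)+\#\{\text{walls among }v^\up,v^\dn\}\right)\in\bZ .
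$$
The walls and the numbers $n_v$ form the \emph{pattern} of $(\phi,\eta)$. A pattern can be \textbf{flipped} at any $v$ with $n_v=0$, as follows.
\begin{itemize}
\item For each $u$ diagonal to $v$, add $1-k$ to $n_u$, where $k$ is the number of walls among the two common neighbors of $u$ and $v$.
\item Then interchange ``wall'' and ``open'' at every neighbor of $v$.
\end{itemize}
Consider all finite sequences of flips starting from the pattern of $(\phi,\eta)$. Let $R$ be the set of vertices at which a flip takes place. Let $O$ be the set of good vertices which are open at some stage.
\end{definition}

Here is the main result.

\begin{theorem}\label{thm:main}
An irreducible representation $L(\phi,\eta)$ of $G$ with half-integral infinitesimal character is unitary if and only if the following conditions hold.
\begin{itemize}
\item[(a)] If $\phi(v)<0$, then $v^\up$ is open.
\item[(b)] There is a finite set $I$ of walls such that $\phi+\iota+\sum_{w\in I}(V_w-H_w)\ge0$.
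\item[(c)] Every bad vertex in $R$ is a wall for $(\phi,\eta)$.
\item[(d)] $O\cap R=\emptyset$.
\end{itemize}
\end{theorem}

Conditions (a) and (b) constrain the two parities separately, while (c) and (d) describe their interaction. When $\phi=\phi_{good}$, conditions (c) and (d) are empty, and more can be said.

\begin{theorem}\label{thm:good}
Suppose that $\phi=\phi_{good}$. Then $L(\phi,\eta)$ is unitary if and only if it lies in an Arthur packet. In that case it lies in $\Pi_\psi$ exactly for those $\psi\ge0$ which have the form $\phi+\sum_{w\in I}(V_w-H_w)$, with $I$ a finite set of bad walls.

Moreover, the good part of any irreducible unitary representation of $G$ with real infinitesimal character lies in an Arthur packet.
\end{theorem}

\subsection{Dirac series}
The real analogue of the conjecture proved in \cite{BDW} is indicated in the introductions of \cite{BC} and \cite{BDW}. We use the following form of it.

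\begin{conjecture}\label{conj}
Every Dirac series representation is a constituent of a module which is cohomologically induced, in the weakly fair range, from a unipotent representation tensored with a unitary character.
\end{conjecture}

\begin{theorem}\label{thm:dirac}
Conjecture \ref{conj} holds for $Sp(2n,\bR)$, and for $SO_0(p,q)$ with $p+q\ge3$.
\end{theorem}

\subsection{Earlier work}
The unitarity of any single representation can be decided by the algorithm of \cite{ALTV}. Classifications valid in all ranks include those for regular integral infinitesimal character \cite{Sa}, for spherical representations of split groups \cite{B}, and for generic representations \cite{LMT}.

The closest work is $p$-adic. Atobe and M\'inguez \cite{AM} proved that the good part of a unitary representation of split $Sp(2n)$ or $SO(2n+1)$ is of Arthur type, and asked about real groups. Lo \cite{Lo} treats the representations of purely bad parity of the same groups. We take two ideas from \cite{AM}: testing unitarity by induction with Speh representations, and removing extreme segments. Their proof uses Jacquet modules and the explicit construction of $p$-adic packets, which are not available here.

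Instead we expand characters as Laurent series in Speh representations. This is suggested by the Laurent phenomenon \cite{FZ}; compare also \cite{KP}. The moves in Section \ref{sec:states} resemble the operations on $p$-adic packets in \cite{At}. Bad parity is reduced to good parity by interpolating $O(n+N,n)$ in $N$, in the spirit of \cite{Ol}.

We use the local results of \cite{A}, supplemented by \cite{AGIKMS}. Like those results, ours therefore rest on the stabilization of the twisted trace formula. We do not classify the complementary series away from half-integral points, we do not treat genuine representations of Spin groups, and we do not compute Dirac cohomology.

\medskip
Section 2 collects preliminaries. Section 3 constructs the expansion of a character in states. Section 4 treats good parity, and Section 5 treats bad parity. The proofs of the three theorems are completed in Section 6. Appendix A gives some examples.

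\section{Preliminaries}

Let $\CR$ be the Grothendieck ring of the groups $GL(n,\bR)$, at half-integral infinitesimal character. It is the polynomial ring on the representations $\delta(\rho,s)$ with parameter $\rho|\cdot|^s$. Let $\CM$ be the corresponding Grothendieck group for the Witt tower of $G$. It is an $\CR$-module under parabolic induction $X\rtimes\pi$, and $\delta(\rho,s)$ and $\delta(\rho,-s)$ act in the same way. We write $X_s=X\otimes|\det|^s$.

Every irreducible representation of $G$ with real infinitesimal character is Hermitian. We use freely the standard facts on unitary induction, unitary reduction, irreducible deformation and limits (see \cite{B}).

\subsection{Langlands classification}
A combination $\phi$ of vertices is \emph{actual} if it is a representation of $W_\bR$, that is, if $\sum_{i\ge0}\phi(\rho,b+2i)\ge0$ for all $(\rho,b)$. A factor $\delta(\rho,s)$ of a standard module contributes the \emph{exponent} $s$, with multiplicity $\dim\rho$. We set $L(\phi,\eta)=0$ if $\eta$ does not belong to a group in the tower. The following facts are standard (\cite{BW}, \cite{HS}, \cite{ABV}), as are their analogues for $GL(n,\bR)$.

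\begin{itemize}
\item[(L1)] If $X$ is irreducible, then $X\rtimes L(\phi,\eta)$ contains $L(\phi+\phi_X+\phi_X^\vee,\eta')$ once for each extension $\eta'$ of $\eta$. The exponents of all other constituents are strictly smaller in the dominance order.
\item[(L2)] Let $t>0$, and let $\Delta$ be a product of modules $\delta(\rho,t)$. If $\pi$ is irreducible with exponents $\le t+\frac12$, then $\Delta\rtimes\pi$ has a unique irreducible quotient, obtained by adding $\Delta$ to the Langlands data. If the exponents of $\pi$ are $<t$, then the other constituents have fewer exponents equal to $t$.
\item[(L3)] The parameters of the constituents of a standard module are congruent modulo the span of the $H_w-V_w$.
\end{itemize}
The bound $t+\frac12$ in (L2) is allowed because $\delta(\rho,t)\times\delta(\rho',t+\frac12)$ is irreducible. For (L3), note that the $H_w-V_w$ are linearly independent, and that the quotient by their span is free on row $1$. The class of $\phi$ in this quotient is determined by the infinitesimal character $\lambda$ and the trace of $\phi(j)e^{\pi i\lambda}$. Both are constant on a block.

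Let $b=2t+1$. Filter the span of the representations with exponents $\le t$ by the number of exponents equal to $t$. By (L2), the \emph{leading form} of $L(\phi,\eta)$ in the associated graded group is
\begin{equation}\label{eq:lead}
\prod_\rho\delta(\rho,t)^{\phi(\rho,b)}\otimes L(\phi^-,\eta),
\end{equation}
where $\phi^-$ is obtained from $\phi$ by moving row $b$ two steps down. Leading forms are multiplicative under induction.

\subsection{Speh representations}
Let $S(v)$ be the unitary representation of a general linear group with parameter $v$. It is a character or a Speh representation. For $\tau\ge0$ put $S(\tau)=\prod S(v)^{\tau(v)}$. Any product of modules $S(v)_t$ with $t\in\{0,\frac12\}$ is irreducible \cite[I.9]{MW}. The ends of the Stein complementary series are given in $\CR$ by (see \cite{BR})
\begin{equation}\label{eq:T}
S(w)_{1/2}\cdot S(w)_{-1/2}=S(V_w)+S(H_w).
\end{equation}
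By induction on $b$, this gives
\begin{equation}\label{eq:top}
S(\rho,b)_t=\delta\left(\rho,t+\tfrac{b-1}2\right)\cdot S(\rho,b-1)_{t-1/2}+f,
\end{equation}
where $f$ involves only the $\delta(\rho',s)$ with $t-\frac{b-1}2\le s<t+\frac{b-1}2$. There is a symmetric formula for the lowest exponent.

Let $\CV$ be the set of vertices of one type, and $\CW$ the set of the others. For $v\in\CV$ and $w\in\CW$ put
$$
x_v=S(v),\qquad x'_v=S(v)_1,\qquad y_w=S(w)_{1/2}.
$$
Let $h_v$ and $g_v$ be the products of the $y_w$ over the horizontal and the vertical neighbors of $v$, respectively. Twisting \eqref{eq:T} gives
\begin{equation}\label{eq:ex}
x_vx'_v=h_v+g_v .
\end{equation}
Consider the $\delta(\rho,s)$ with $(\rho,2|s|+1)\in\CV$. By \eqref{eq:top} and induction on $|s-\frac14|$, each of them is a Laurent polynomial in the $x_v$ and $y_w$, with denominators from rows $\le\max(2s-1,-2s)$. On $\CM$ only the values $s\ge0$ are needed, and then only the $x_v$ occur in denominators.

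\begin{lemma}\label{l:GL}
Let $v=(\rho,b)\in\CV$.
\begin{enumerate}
\item $S(v)\times\delta(\rho,\frac{b-1}2)$ is irreducible.
\item $S(v)\times\delta(\rho,\frac{b+1}2)$ has length two. One constituent is $y_{v^\up}$. The other is a quotient of $\prod_{\rho'\sim\rho}\delta(\rho',\frac b2)\times S(v^\dn)_{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $S(\rho,b)_t$ are distinct primes of $\CR$, by induction on $b$. Indeed, a factorization of \eqref{eq:top} would make $S(\rho,b-1)_{t-1/2}$ a divisor of $S(\rho,b)_t$. By \eqref{eq:T}, it would then divide $\prod_{\rho'\sim\rho}S(\rho',b-1)_t$.

Let $\delta$ be the second factor, and let $X$ be a constituent of $x_v\delta$. Monomials in the $x_u$ and $y_w$ are distinct irreducible representations. So Laurent expansions of representations have nonnegative coefficients, and the expansion of $X$ is a subsum of that of $x_v\delta$.

Suppose that $x_v$ divides every term of $X$. Then $X=x_vP$ with $P\in\CR$, and $P$ has the infinitesimal and central characters of $\delta$. So $P$ is a combination of $\delta$ and of principal series of $GL(2,\bR)$. The latter are excluded by (L1). Hence $X=x_v\delta$.

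In case (1), $\delta$ has no $x_v$ in its denominator, so we are done. In case (2), formula \eqref{eq:top} for $x'_v$ gives $x_v\delta=(h_v+g_v-x_vf)/y_{v^\dn}$, where $f$ has no $x_v$ in its denominator. Exactly two terms are not divisible by $x_v$, so the length is at most two.

Now take leading forms at the lowest exponent $b-1$ times. What remains is $\delta(\rho,\frac{b-1}2)\times\delta(\rho,\frac{b+1}2)$, whose two constituents are given by \eqref{eq:T}. This yields two constituents with the stated Langlands data.
\end{proof}

\subsection{Intertwining operators}
Let $U=S(\tau)$, and let $\pi$ have finite length. Consider the standard operator $J(s):U_s\rtimes\pi\to U_{-s}\rtimes\pi$. We say that $\pi$ is \textbf{$U$-scalar} if the leading term of $J(s)$ at $s=0$ is $cs^k\cdot\mathrm{id}$. We call $cs^k$ the \emph{symbol}. Subquotients of $\pi$ are then $U$-scalar with the same symbol. For $U=S(v)$ we say \emph{$v$-scalar}.

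\begin{lemma}\label{l:scalar}
\begin{enumerate}
\item Let $M$ be a product of modules $S(u)_t$ with $t\in\{0,\frac12\}$. Then $M\rtimes\pi$ is $U$-scalar if and only if $\pi$ is. The symbols differ by a factor $c(U,M)$ which is computed in a general linear group.
\item If $\pi$ is $U$-scalar and $U'$-scalar, then it is $U\times U'$-scalar. The symbols multiply, up to a factor independent of $\pi$.
\item Let $\pi$ be irreducible and unitary. Then each constituent of $U\rtimes\pi$ is $U$-scalar. The form on $U_s\rtimes\pi$ is definite for small $s>0$ if and only if $\pi$ is $U$-scalar.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator for $M\rtimes\pi$ moves $U_s$ past $M$, applies $J(s)$, and moves $U_{-s}$ back. Since $U\times M$ is irreducible, the leading coefficients of the first and last steps are inverse to each other up to a scalar. This proves (1). The same factorization proves (2).

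If $\pi$ is unitary, then $J(s)$ is a multiple of a unitary operator for imaginary $s$, and $J(-s)J(s)$ is scalar. So the leading coefficient $A$ can be scaled to be a self-adjoint involution. This gives the last assertion. For $M=U$, the first and last steps have scalar leading coefficients. Hence each eigenspace of $A$ is $U$-scalar.
\end{proof}

\subsection{Arthur packets}
Assume that the tower is quasi-split, and fix Whittaker data. Let $\psi\ge0$ be a parameter for one of its groups, consisting of good vertices. For $\ep:\supp\psi\to\{\pm1\}$, extended multiplicatively, let $\pi(\psi,\ep)$ be the sum of the members of $\Pi_\psi$ with character $\ep$. It is unitary, and it vanishes unless $\ep(\psi)=1$. We use the following results of \cite[Theorems 2.2.1, 2.4.1, 2.4.4, Propositions 2.4.3, 7.4.1]{A}. For the formulation with $O(p,q)$, see \cite{AGIKMS}.

\begin{itemize}
\item[(A1)] $\sum_\ep\ep(s_\psi)\pi(\psi,\ep)$ corresponds to the twisted character of $S(\psi)$ under endoscopic transfer. Here $s_\psi$ is the part of $\psi$ in the even rows. Transfer commutes with parabolic induction and matches tempered characters.
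\item[(A2)] For $v$ good, $S(v)\rtimes\pi(\psi,\ep)=\bigoplus\pi(\psi+2v,\ep')$, summed over the extensions $\ep'$ of $\ep$. If $v\in\supp\psi$, then $\pi(\psi,\ep)$ is $v$-scalar. Its symbol is $\ep(v)$ times the leading term of
$$r_v(s)\,\frac{L(s,v\otimes\psi)}{\epsilon(s,v\otimes\psi)L(s+1,v\otimes\psi)},$$
where $r_v$ depends only on $v$ and the group.
\item[(A3)] $L(\psi,\eta)$ occurs in $\pi(\psi,\ep_\eta)$, where $\ep_\eta(\rho,b)=\eta(\rho)^b$.
\end{itemize}
By (A2), the $\pi(\psi,\ep)$ for different $\ep$ have no common constituent.

\begin{lemma}\label{l:packet}
\begin{enumerate}
\item Suppose that $\psi'=\psi+\sum k_w(H_w-V_w)$, and that $v$ lies in both supports. Then the $v$-symbols of $(\psi,\ep)$ and $(\psi',\ep')$ agree if and only if $\ep'(v)=\ep(v)\prod\chi_w(v)^{k_w}$.
\item Let $b\ge2$ be the top row of $\psi$. The parameter of a member of $\Pi_\psi$ has no higher row, and its row $b$ has dimension at most that of row $b$ of $\psi$. The members for which equality holds are the $L(\phi,\eta)$ such that $\phi=\psi$ in row $b$ and $L(\phi^-,\eta)\in\Pi_{\psi^-}$. The multiplicities in the two packets agree.
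\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $V_w=w\otimes(|\cdot|^{1/2}\oplus|\cdot|^{-1/2})$ and $H_w=w\otimes D_1$. By the formulas for archimedean local factors, replacing $H_w$ by $V_w$ multiplies the function in (A2) by
$$\prod_t\left(-\frac{s+t+1/2}{s+t-1/2}\right),$$
where $|\cdot|^t$ runs over the unramified constituents of $v\otimes w$. There are none unless $v=(\rho,b)$ and $w=(\rho,c)$ lie in the same column. In that case the factors for $t$ and $-t$ have product $1$ at $s=0$, except that $t=\frac12$ gives $-1$. This value of $t$ occurs $\min(b,c)$ times.

(2) Take leading forms \eqref{eq:lead} in (A1). There is no cancellation in the sum over $\ep$.
\end{proof}

\subsection{Other signatures}\label{sec:sig}
Let $G$ be orthogonal of any signature. There are an even number $k$ and a quasi-split orthogonal group $G^+$ with a $\theta$-stable Levi subgroup $U(1)^k\times G$. Let $\pi\mapsto\pi^+$ be cohomological induction with a very dominant character of $U(1)^k$. It adds $k$ distant good vertices $(D_{a_i},1)$ to the parameter. The sign function $\eta$ of $\pi$ is by definition the restriction of that of $\pi^+$.

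This functor is exact and preserves irreducible and standard modules, and $\pi^+$ is unitary if and only if $\pi$ is (\cite{V}, \cite{KV}). In particular it commutes with any given finite subset of $\CR$, once the $a_i$ are large. By \cite{MR1}, $\pi\in\Pi_\psi$ if and only if $\pi^+\in\Pi_{\psi+\sum(D_{a_i},1)}$.

We may therefore work with quasi-split groups, and we apply the results to other groups through $\pi^+$. Lemmas \ref{l:greedy} and \ref{l:dense} will show that the distant vertices do not affect conditions (a)--(d).

\section{Expansion in states}\label{sec:states}

In Sections 3 and 4, all parameters consist of good vertices. So $\CV$ is the set of good vertices and $\CW$ is the set of bad ones.

\subsection{States}
The following identities are immediate:
$$
\chi_w(V_{w'})=-1\iff w=w',\qquad \chi_w(H_{w'})=\chi_{w'}(H_w),\qquad \chi_w(H_w)=1 .
$$
Also, the function $\chi_{v^\up}\chi_{v^\dn}$ on $\CV$ is $-1$ at $v$ and $1$ elsewhere.

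Consider pairs $(\psi,\ep)$, where $\psi$ is a finite integral combination of $\CV$ and $\ep:\CV\to\{\pm1\}$ is a function. Classify $w\in\CW$ by the two signs $(\ep(H_w)\chi_w(\psi),\ \ep(V_w))$:
$$
(+,+)\ \text{open},\qquad(-,+)\ H\text{-wall},\qquad(+,-)\ V\text{-wall},\qquad(-,-)\ \text{forbidden}.
$$
A \emph{configuration} is a pair with no forbidden vertex and finitely many $V$-walls. The \emph{move} at a $V$-wall $w$ is
$$(\psi,\ep)\longmapsto(\psi+H_w-V_w,\ \ep\chi_w).$$
It turns $w$ into an $H$-wall and does not affect the other vertices of $\CW$. Its inverse is also called a move. A \textbf{state} is a class of configurations under moves. A state has at most one representative with a given $\psi$.

Each state has a unique \emph{flat} representative, meaning one without $V$-walls. It has the form $(\phi,\ep_\eta)$, and we write $\sigma=(\phi,\eta)$. Its walls are the bad walls of Definition \ref{def:pattern}. For any other representative $(\psi,\ep)$,
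\begin{equation}\label{eq:flat}
\phi=\psi+\sum_{w\text{ a }V\text{-wall}}(H_w-V_w).
\end{equation}

Let $w$ be a wall adjacent to $v$. We say that $w$ \emph{faces} $v$ if it is a horizontal neighbor and an $H$-wall, or a vertical neighbor and a $V$-wall. Otherwise it is \emph{turned away} from $v$. Let $a_v$ be the number of walls turned away from $v$. Multiplying the relevant signs over the neighbors gives $(-1)^{a_v}=\chi_{v^\up}\chi_{v^\dn}(\psi)=(-1)^{\psi(v)}$. So
$$n_v=\tfrac12(\psi(v)+a_v)$$
is an integer. It is invariant under moves.

Given a state $\sigma$, choose a representative with $a_v=0$, and change the sign of $\ep(v)$. Every neighbor of $v$ switches between being open and being a wall facing $v$. This defines an involution $f_v$ on states which preserves $n_v$. When $n_v=0$, it is the flip of Definition \ref{def:pattern}.

\subsection{Packets with large support}

\begin{lemma}\label{l:flat}
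Let $\psi\ge0$. Suppose that $(\rho,b)\in\supp\psi$ with $b>2$ implies $(\rho,b-2)\in\supp\psi$. Then $\pi(\psi,\ep_\eta)=L(\psi,\eta)$.
\end{lemma}

\begin{proof}
Let $\pi=L(\phi,\eta')$ occur in $\pi(\psi,\ep)$. By (A1) and (L3), $\phi=\psi+\sum k_w(H_w-V_w)$. For suitable $\tau$, the constituent $L(\phi+2\tau,\eta')$ of $S(\tau)\rtimes\pi$ lies in both $\Pi_{\psi+2\tau}$ and $\Pi_{\phi+2\tau}$. So (A3) and Lemma \ref{l:packet}(1) give $\ep(V_w)=(-1)^{k_w}$ whenever $V_w$ is supported in $\supp\psi$.

It is therefore enough to prove the following claim: if all these $k_w$ are even, then $\phi=\psi$ and $\pi$ has multiplicity one. We use induction on $\dim\psi$. The tempered case is known, so let $b\ge2$ be the top row of $\psi$. Then $k_w=0$ in the rows $\ge b$.

Let $v=(\rho,b)$, $m=\psi(v)$ and $w=v^\dn$, so that $\phi(v)=m-k_w\ge0$. We show that $k_w\le0$. This is clear if $m=0$. Otherwise $k_w$ is even, so it suffices to show that $k_w\le1$. That is clear if $m=1$.

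Let $m\ge2$. Then $\pi$ is a quotient of $S(v)\rtimes\pi_1$, where $\pi_1$ has parameter $\psi-2v$ by induction. Put $\delta=\delta(\rho,\frac{b-1}2)$. The module $S(v)$ commutes with $\delta$ by Lemma \ref{l:GL}(1), and it is a quotient of $\delta\times S(w)_{-1/2}$. Hence $\pi$ is a quotient of $\delta^{m-1}\rtimes Z$, where $Z$ is irreducible with exponents $\le\frac{b-1}2$. By (L2), $\phi(v)\ge m-1$.

Thus $\phi\ge\psi$ in row $b$. By Lemma \ref{l:packet}(2), equality holds and $L(\phi^-,\eta')\in\Pi_{\psi^-}$. The integers $k_w$ are unchanged, so the induction hypothesis applies.
\end{proof}

\begin{lemma}\label{l:move}
Suppose that $\psi\ge0$ contains all neighbors of $w$. Put $P=\pi(\psi+V_w,\ep)$ and $Q=\pi(\psi+H_w,\ep\chi_w)$. Then
$$y_w\,\pi(\psi,\ep)=\pm P\pm Q.$$
If $w$ is a $V$-wall for $(\psi+V_w,\ep)$, then $P=Q$. If it is forbidden, then $P=0$.
\end{lemma}

\begin{proof}
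By \eqref{eq:T}, the constituents of $S(w)_{1/2}\times S(\psi)\times S(w)_{-1/2}$ are $S(\psi+V_w)$ and $S(\psi+H_w)$. So (A1) gives a signed sum over $\ep$ of the asserted identities.

We separate the summands by their $v$-symbols, for $v\in\supp\psi$. By Lemma \ref{l:packet}(1), $P$ and $Q$ have the same symbols $\ep(v)c_v$. By Lemma \ref{l:scalar}, the left side has symbols $\ep(v)c'_v$. Here $c_v$ and $c'_v$ do not depend on $\ep$. For trivial $\ep$, the left side and $P$ both contain $L(\psi+V_w,1)\ne0$. So $c_v=c_v'$, and the identity follows.

Now let $\ep(V_w)=-1$, and put $e=\ep(H_w)\chi_w(\psi)$. For $(\psi+V_w,\ep)$, the vertex $w$ is a $V$-wall if $e=-1$, and forbidden if $e=1$. Note that $Q=0$ unless $\ep(\psi)e=1$. If $\ep(\psi)=1$, then $P=0$, and also $Q=0$ when $e=-1$. If $\ep(\psi)=-1$, then $\pi(\psi,\ep)=0$. So $P=Q$, and $Q=0$ when $e=1$.
\end{proof}

A finite set $B\subset\CV$ is a \emph{lower set} if it is closed under downward diagonal steps. If $w^\up\in B$, then $B$ contains all neighbors of $w$. We call $\tau$ \emph{large} if it is a large multiple of the sum of a large lower set.

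Let $\psi\ge0$, and let $\tau$ be a large multiple of the sum of a lower set $B\supset\supp\psi$. By Lemma \ref{l:move}, $\pi(\psi+2\tau,\ep)$ vanishes if some $w$ with $w^\up\in B$ is forbidden. Otherwise it is unchanged when all $V$-walls of this kind are moved. By Lemma \ref{l:flat},
\begin{equation}\label{eq:irr}
\pi(\psi+2\tau,\ep)=L(\phi+2\tau,\eta),
\end{equation}
where $(\phi,\ep_\eta)$ is the resulting flat pair.

\subsection{The expansion}
We keep only the states $\sigma=(\phi,\eta)$ such that $L(\phi+2\tau,\eta)\ne0$ for large $\tau$. This condition depends only on $\eta$ and on the tempered multiplicities of $\phi$ modulo $2$. For a representation $\pi$, define
$$
[\pi:\sigma]=\lim_\tau\,[S(\tau)\rtimes\pi:L(\phi+2\tau,\eta)],\qquad\wht\pi=\sum_\sigma[\pi:\sigma]\,\sigma .
$$
The multiplicities are nondecreasing in $\tau$ by (L1). The formal sum may be infinite. If $\pi=L(\phi,\eta)$, then $(\phi,\eta)$ occurs in $\pi$ for every extension of $\eta$. We call these the \emph{Langlands states} of $\pi$. Put
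$$
x_v(\phi,\eta)=(\phi+2v,\eta),\qquad
y_w(\phi,\eta)=\begin{cases}(\phi+V_w,\eta)&w\text{ a wall},\\(\phi+V_w,\eta)+(\phi+2H_w-V_w,\eta)&w\text{ open}.\end{cases}
$$
On an arbitrary representative this reads
\begin{equation}\label{eq:y}
y_w(\psi,\ep)=(\psi+V_w,\ep)+(\psi+H_w,\ep\chi_w),
\end{equation}
where a term in which $w$ is forbidden is omitted. In each term, $w$ has changed from a wall to an open vertex or conversely.

\begin{proposition}\label{p:expand}
\begin{enumerate}
\item The expansion of $\pi(\psi,\ep)$ is the sum of the states $(\psi,\ep')$ with $\ep'$ extending $\ep$, each taken once. The member of $\Pi_\psi$ in which $(\psi,\ep')$ occurs depends only on the restriction of $\ep'$ to any lower set containing $\supp\psi$.
\item The map $\pi\mapsto\wht\pi$ extends to an injective additive map which commutes with all $x_v$ and $y_w$. Each $n_v$ is bounded below on the terms of $\wht\pi$.
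\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from (A2) and \eqref{eq:irr}.

For (2), recall that a standard module is obtained from a tempered one by applying a polynomial in the $x_v^{\pm1}$ and $y_w$. By (A2) and Lemma \ref{l:move}, $S(\tau)\rtimes\pi$ is therefore a finite combination of modules \eqref{eq:irr} when $\tau$ is large. This gives finiteness of the multiplicities and the bound on $n_v$.

It also reduces compatibility with $y_w$ to the modules \eqref{eq:irr}. For these, $P$ and $Q$ in Lemma \ref{l:move} are irreducible or zero, with different parameters. So both signs are positive, which is \eqref{eq:y}. Compatibility with $x_v$ is clear, and injectivity follows from (L1).
\end{proof}

\begin{proposition}\label{p:flip}
Let $n$ be the minimum of $n_v$ on the terms of $\wht\pi$. If $n\le0$, then the part of $\wht\pi$ on which $n_v=n$ is invariant under $f_v$.
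\end{proposition}

\begin{proof}
Let $\CF^n$ be the group of formal sums of states with $n_v\ge n$. All $x_u$ and $y_w$ preserve this filtration. Let $w$ be a neighbor of $v$, and use representatives with $a_v=0$. On the associated graded group, $y_w$ acts by the first term of \eqref{eq:y} if $w$ is horizontal, and by the second term if $w$ is vertical. These operators are bijective.

Both $h_v$ and $g_v$ add to $\psi$ the sum of the vertices diagonal to $v$. In addition, $g_v$ multiplies $\ep$ by $\chi_{v^\up}\chi_{v^\dn}$. Hence $g_v=h_vf_v$ on the graded group.

Let $\CN$ be the set of virtual representations $m$ such that $(h_v-g_v)^k\wht m\in\CF^1$ for some $k$. It suffices to show that $\CN$ contains everything, since then a power of $1-f_v$ kills the part in question. We note three properties of $\CN$.
\begin{itemize}
\item It contains each $\pi(\psi,\ep)$. Indeed, its states have $n_v\ge0$. Those with $n_v=0$ have $\psi(v)=a_v=0$, so $f_v$ permutes them.
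\item It is stable under the $x_u$ and $y_w$, and under $x'_v$. Indeed, $(h_v-g_v)x'_v=(h_v^2-g_v^2)/x_v$. This acts as a polynomial in the $x_u$, because $y_w^2$ acts as $S(V_w)+S(H_w)$.
\item If $x_um\in\CN$ with $u\ne v$, or if $y_{v^\dn}m\in\CN$, then $m\in\CN$.
\end{itemize}
Now $\delta(\rho,s)$ preserves $\CN$, by induction on $s\ge0$. For $s>0$, use \eqref{eq:top} for $y_{(\rho,2s)}$ if $(\rho,2s-1)\ne v$, and for $x'_v$ otherwise. Since $\CN$ contains the tempered representations, we are done.
\end{proof}

\begin{corollary}\label{c:scalar}
Suppose that for large $\tau$ all constituents of $S(\tau)\rtimes\pi$ have the same $v$-symbol. This holds, for instance, if $\pi$ is $v$-scalar. Then $n_v\ge1$ on all states of $\pi$.
\end{corollary}

\begin{proof}
Otherwise $\pi$ contains two states $\sigma$ and $f_v\sigma$. They have representatives with the same $\psi$ and opposite $\ep(v)$. By \eqref{eq:irr} and (A2), their symbols are opposite.
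\end{proof}

\section{Unitary dual -- good parity}

We call $\pi$ \textbf{thin} if all of its states satisfy $n_v\ge0$ for all $v$. By Proposition \ref{p:flip}, the set of states of a thin representation is closed under flips. For a state with all $n_v\ge0$, condition (a) says that $v^\up$ is open whenever $n_v=0$.

\begin{theorem}\label{thm:equiv}
For $\pi=L(\phi,\eta)$ of good parity, the following are equivalent.
\begin{enumerate}
\item[(i)] $\pi$ is unitary.
\item[(ii)] For each good $v$, every constituent of $S(v)\rtimes\pi$ is $v$-scalar.
\item[(iii)] $\pi$ is thin.
\item[(iv)] $(\phi,\eta)$ satisfies {\rm(a)} and {\rm(b)}.
\item[(v)] $\pi$ lies in an Arthur packet.
\end{enumerate}
\end{theorem}

The implication (v)$\Rightarrow$(i) is Arthur's. Lemma \ref{l:scalar}(3) gives (i)$\Rightarrow$(ii). Corollary \ref{c:scalar} gives (ii)$\Rightarrow$(iii), since $x_v$ raises $n_v$ by one. The next two subsections prove the remaining implications.

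\subsection{Construction of an Arthur parameter}

\begin{lemma}\label{l:diag}
Let $\sigma$ be a state of a thin representation. If $u,v$ are diagonal to each other and $n_u=n_v=0$, then both common neighbors are open.
\end{lemma}

\begin{proof}
If both are walls, the flip at $v$ gives $n_u=-1$. Suppose that one of them, $w$, is a wall, and that the other, $w'$, is open. Let $w$ face $v$, and let every other wall adjacent to $u$ or $v$ face that vertex.

Flip at $v$, move $w'$ so that it faces $u$, flip at $u$, and move $w$ so that it faces $v$. We are back in the same situation, and $\psi$ has changed by a fixed element $\pm(H_w-V_w)\pm(H_{w'}-V_{w'})$. This element is nonzero of dimension $0$, so it has a negative coefficient. Repeating the process makes some $n_z$ negative.
\end{proof}

\begin{lemma}\label{l:greedy}
If $\pi=L(\phi,\eta)$ is thin, then $\sigma=(\phi,\eta)$ satisfies {\rm(a)}, and it has a representative $(\psi,\ep)$ with $\psi\ge0$. One can arrange that $\psi$ and $\phi$ have the same top row, and differ only within the lower set generated by the vertices where $\phi$ is negative.
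\end{lemma}

\begin{proof}
Suppose that $n_v=0$ and that $v^\up$ is a wall. By \eqref{eq:flat}, the flip at $v$ changes $\phi$ by $(V_{v^\up}-H_{v^\up})\pm(V_{v^\dn}-H_{v^\dn})$. The highest term of this is $+v^{\up\up}$. This contradicts (L1), so (a) holds.

Start with the flat representative, and treat the rows from the top down, by moves and flips. Before row $r$ is treated, we will have a configuration $(\psi,\ep)$ with $\psi\ge0$ above row $r$, and with no $V$-wall in the rows $\le r$.

Let $u$ in row $r$ satisfy $\psi(u)<0$. Only $u^\up$ and $u^\dn$ can be turned away from $u$, so $n_u=0$. We claim that $u^\up$ is open. Granting this, $\psi(u)=-1$ and $u^\dn$ is an $H$-wall. We move $u^\dn$, which makes $\psi(u)=0$ and otherwise changes only lower rows. Then we flip at $u$, which makes $u^\dn$ open. These operations do not affect $\psi(u')$ or the vertical neighbors of $u'$, for any other $u'$ in row $r$. Doing this for all such $u$ completes the step.

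We prove the claim for all such $u$ before row $r$ is changed. Suppose first that a vertex $v$ in row $r+1$, diagonal to $u$, has been flipped. Then still $n_v=0$, and Lemma \ref{l:diag} applies. Otherwise $n_u$ has not changed, so $u^\up$ was open in $\sigma$ by (a). It could since have changed only through a flip at $u^{\up\up}$. But our procedure flips there only when $u^\up$ is a wall. This proves the claim.

At the end $\psi\ge0$. The states having a representative with this $\psi$ are closed under flips, so $\sigma$ is one of them. The last assertion is clear from the construction, because $\phi$ is nonnegative in its top row.
\end{proof}

\subsection{Identification of the Langlands quotient}
If $\sigma=(\phi,\eta)$ satisfies (b), then it occurs in a member of some Arthur packet, by Proposition \ref{p:expand}. So the next result gives (iv)$\Rightarrow$(v).

\begin{proposition}\label{p:unique}
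Let $\sigma=(\phi,\eta)$ be a state which satisfies {\rm(a)}, with $\phi$ actual. If $\sigma$ occurs in a member $\pi$ of an Arthur packet, then $\pi=L(\phi,\eta)$.
\end{proposition}

\begin{proof}
We use induction on the index $b$ of the top row of the Langlands parameter of $\pi$, and then on the dimension of that row.

\emph{Step 1.} Suppose that $\pi\in\Pi_\psi$, and that $\psi$ and $\phi$ have the same top row. For some $\tau$, the module $L(\phi+2\tau,\eta)$ occurs in $S(\tau)\rtimes\pi$. By taking leading forms repeatedly, we may assume that $\tau$ has no row above the top row of $\psi$. If that is row $1$, everything is tempered and the assertion is clear.

Otherwise take leading forms once more, and use Lemma \ref{l:packet}(2). We find that the parameter of $\pi$ has the same top row as $\psi$. Also, $\sigma^-=(\phi^-,\eta)$ occurs in the corresponding member $\pi^-$ of $\Pi_{\psi^-}$.

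The walls of $\sigma$ and $\sigma^-$ differ only at the vertices $v^\dn$, for $v$ in the top row of $\psi$. For $u=v^{\dn\dn}$ we have $\psi^-(u)>0$. So $n_u(\sigma^-)\ge1$, and hence $\phi^-(u)\ge0$. Thus $\sigma^-$ satisfies (a). By induction $\pi^-=L(\phi^-,\eta)$, and so $\pi=L(\phi,\eta)$.

\emph{Step 2.} In general, $\pi$ is thin. Apply Lemma \ref{l:greedy} to a Langlands state of $\pi$. This gives a representative $(\psi,\ep')$, with $\psi\ge0$ having the same top row as the parameter of $\pi$. This state occurs in a member of $\Pi_\psi$, which is $\pi$ by Step 1.

Hence $\sigma$ has a representative $(\psi,\ep)$ with $\ep=\ep'$ on $\supp\psi$. Since $\phi$ is actual, \eqref{eq:flat} shows that a $V$-wall in a row $\ge b-1$ must have the form $w=v^\dn$ with $v=(\rho,b)\in\supp\psi$. If there is none, Step 1 applies. We assume that there is one, and derive a contradiction.

We have $\ep(V_w)=-1$ and $\ep'(V_w)=1$. So $b\ge3$, and $u=w^\dn$ has $\psi(u)=0$. By (a), $n_u(\sigma)\ge1$, so at least two walls are turned away from $u$. The wall $w$ faces $u$. Hence
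\begin{equation}\label{eq:z}
\text{some horizontal neighbor $z$ of $u$ is a $V$-wall for $(\psi,\ep)$.}
\end{equation}

\emph{Step 3.} Let $A$ be the irreducible summand of $S(u)\rtimes\pi$ in which $x_u\sigma$ occurs. It lies in $\pi(\psi+2u,\ep)$. So $w$ is a $V$-wall for all of its states, and the top row of its Langlands parameter is smaller than that of $\pi$. By induction, $A=L(\phi+2u,\eta)$.

Write $\pi$ as the Langlands quotient of $\delta(\rho,\frac{b-1}2)\rtimes\pi_1$. By Lemma \ref{l:packet}(2), $\pi_1\in\Pi_{\psi_1}$, where $\psi_1=\psi-v+u$. Since $A$ is a quotient of $S(u)\times\delta(\rho,\frac{b-1}2)\rtimes\pi_1$, Lemma \ref{l:GL}(2) leaves two cases.

In the first case, $A$ is a quotient of $y_w\rtimes\pi_1$. By \eqref{eq:y}, a state of this module is represented either with $\psi_1+V_w=\psi+2u$ and $w$ not a $V$-wall, or with $\psi_1+H_w$ and $w$ not an $H$-wall. The state $x_u\sigma$ has neither form.

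In the second case, $A$ is a quotient of $\prod_{\rho'\sim\rho}\delta(\rho',\frac{b-2}2)\rtimes Z$. Here $Z$ is a constituent of $y_{w'}\pi_1$, where $w'=u^\dn$. (If $b=3$, omit all terms involving $w'$.) By (L2), $Z=L(\phi_Z,\eta)$, where
\begin{equation}\label{eq:AZ}
\phi+2u=\phi_Z+H_w-H_{w'} .
\end{equation}
The state $(\phi_Z,\eta)$ has a representative with first entry $\psi_1+V_{w'}$ or $\psi_1+H_{w'}$. Expand both sides of \eqref{eq:AZ} by \eqref{eq:flat}, and compare the coefficients of $H_z-V_z$. By \eqref{eq:z}, we find that $z$ is a wall for $(\phi_Z,\eta)$.

On the other hand, $\chi_z(H_w-H_{w'})=-1$. So by \eqref{eq:AZ}, $z$ is a wall for exactly one of $(\phi,\eta)$ and $(\phi_Z,\eta)$. This contradicts \eqref{eq:z}.
\end{proof}

This completes the proof of Theorem \ref{thm:equiv}.

\subsection{Connectedness}

\begin{lemma}\label{l:dense}
Let $\pi\in\Pi_\psi$, and represent all of its states with first entry $\psi$. Let $\sigma_0$ be a Langlands state of $\pi$. Let $B$ be a lower set containing $\supp\psi$, and containing $w^\up$ for each $V$-wall $w$ of $\sigma_0$. Then for every state $\sigma$ of $\pi$, finitely many flips take $\sigma_0$ to a state which agrees with $\sigma$ on $B$. Only flips in columns which meet $B\setminus\supp\psi$ are needed.
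\end{lemma}

\begin{proof}
By Proposition \ref{p:expand}(1), we may change $\sigma$ outside $B$. So assume that $w^\up\in B$ for all of its $V$-walls $w$, and that $\sigma$ agrees with $\sigma_0$ on the columns which miss $B$. Call two states \emph{close} if each can be flipped so as to agree with the other on any given finite set. Flips are local, so this is an equivalence relation.

For $u\in\CV$, let $c(u)$ be $\psi(u)$ plus the number of horizontal neighbors of $u$ which are $V$-walls. Then $c(u)$ is congruent modulo $2$ to the number of vertical neighbors which are $H$-walls. So if $c(u)=0$, and if $u^\up$ and $u^\dn$ are not both $H$-walls, then $n_u=0$.

Thus flips slide a $V$-wall along its column through vertices with $c=0$, and two $V$-walls which meet cancel. If a $V$-wall can slide upward forever, then the limit is a state of $\pi$ close to the original one. For the reverse direction, flip a high vertex of the column, and slide the lower of the two new $V$-walls down.

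Use these operations to minimize first the number of $V$-walls of $\sigma$, and then the sum of their rows. The vertex directly below a $V$-wall then has $c>0$, if it exists. So (a) holds. Above each $V$-wall there is a first vertex with $c>0$, and there is no wall in between.

Charge each $V$-wall once to each of these two vertices. A vertex which is charged twice has no $H$-wall as a vertical neighbor, so it has $c\ge2$. By \eqref{eq:flat}, the coefficient of $u$ in the flat parameter is $c(u)$ minus the number of $V$-walls among $u^\up,u^\dn$. The charging shows that the sums of these coefficients over the upper parts of each column are nonnegative. So the flat parameter is actual. By Proposition \ref{p:unique}, $\sigma$ is now a Langlands state of $\pi$.

It remains to compare two Langlands states whose functions $\eta$ differ at a single $\rho$. Their functions $\ep$ differ exactly on column $\rho$. So $\psi$ vanishes on this column, and none of its vertices has a $V$-wall as a horizontal neighbor. That is, $c=0$ on the column. Flipping it from the bottom upward shows that the two states are close.
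\end{proof}

\begin{corollary}\label{c:frozen}
For $\pi\in\Pi_\psi$ and $v$ good, the following are equivalent:
\begin{enumerate}
\item $v\notin R$;
\item $\ep(v)$ is constant on the states $(\psi,\ep)$ of $\pi$;
\item $n_v\ge1$ on all states of $\pi$;
\item $S(v)\rtimes\pi$ is irreducible.
\end{enumerate}
\end{corollary}

\begin{proof}
Lemma \ref{l:dense} gives (1)$\Rightarrow$(2). Closure under flips gives (2)$\Rightarrow$(3)$\Rightarrow$(1), and (A2) gives (4)$\Rightarrow$(2).

Assume (1). The flips in Lemma \ref{l:dense} can also be applied to $x_v\sigma_0$. By Proposition \ref{p:expand}(1), the summand of $S(v)\rtimes\pi$ containing $x_v\sigma_0$ then contains every state of $S(v)\rtimes\pi$. These states have multiplicity one, so (4) follows.
\end{proof}

\section{Unitary dual -- bad parity}

We now reverse the roles: $\CV$ is the set of bad vertices of $G$, and $\CW$ is the set of good ones. Let $\CS$ be the polynomial ring on the $\delta(\rho,s)=\delta(\rho,-s)$ with $s\ge0$ and $(\rho,2s+1)\in\CV$. A \emph{bad parameter} is an actual combination of $\CV$ whose tempered multiplicities are even.

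\subsection{Separating the parities}
For each bad parameter $\phi$ there is an element $P_\phi\in\CS$ such that
\begin{equation}\label{eq:prod}
L(\phi+\phi_0,\eta)=P_\phi\cdot L(\phi_0,\eta).
\end{equation}
This holds for every tower in which $\CV$ is bad, and every $L(\phi_0,\eta)$ of good parity. It is a standard consequence of the Kazhdan--Lusztig--Vogan formulas in the form given in \cite{ABV}. Indeed, the centralizer of $e^{2\pi i\lambda}$ in the dual group has one factor for each parity. So the geometric parameter space is a product. Its bad factor depends only on the infinitesimal character of $\phi$, and carries no nontrivial equivariant local systems.

For $O(p,q)$, this gives \eqref{eq:prod} on $SO(p,q)$. No twist by $\det$ can intervene. The reason is that for $X$ of bad parity, the part of the $\mathfrak n$-homology of $X\rtimes\pi_0$ with bad infinitesimal character on the general linear factor involves only $\pi_0$.

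Let $\phi$ be a combination of $\CV$ with even tempered multiplicities. Then $O(\phi)=\{w\in\CW:\chi_w(\phi)=-1\}$ is finite, and $\phi=2\sum m_vv+\sum_{w\in O(\phi)}V_w$ with $m_v\in\bZ$. Put
$$
M_\phi=\prod_vx_v^{m_v}\prod_{w\in O(\phi)}y_w .
$$
In Definition \ref{def:pattern} we have $n_v=m_v+1$, and $O(\phi)$ is the set of open good vertices. So flips at bad vertices act on these monomials. By \eqref{eq:T} and \eqref{eq:top}, every element of $\CS$ is a finite combination of the $M_\phi$. The combination is unique by (L1).

\subsection{Compact groups of large rank}
Let $T_N$ be the trivial representation of the compact orthogonal group in $N$ variables. Let $L_N(\phi)$ be the representation obtained by adding the bad parameter $\phi$ to its Langlands data. The integer $N$ is always large compared to the other data.

For one parity of $N$, the set $\CV$ is bad for the tower of $T_N$. Consider the other parity, so that Sections 3 and 4 apply. The parameter $\phi_N$ of $T_N$ is the part of $\iota$ with $a(\rho)\le N-2$. All simple roots are compact, so $\eta(H_w)=-1$ for all $w\in\CW$ in row $1$ in our range (\cite{Sh}).

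Let $(\phi_N,\ep)$ be any state of $T_N$. By induction on the row, every $w\in\CW$ in our range has $\ep(H_w)\chi_w(\phi_N)=-1$, and hence $\ep(V_w)=1$. So all states of $T_N$ agree in this range, and all $w$ there are $H$-walls. The monomial $M_\phi$ acts on these states by adding $\phi$. The resulting pattern is that of Definition \ref{def:pattern}.

For large $\tau$ in our range, $S(\tau)M_\phi T_N$ therefore has the same expansion as $\pi(\phi_N+\phi+2\tau,\ep_\eta)$. By Lemma \ref{l:flat}, it equals $L_N(\phi+2\tau)$. This has two consequences.
\begin{itemize}
\item If all $m_v\ge0$, then $M_\phi T_N=L_N(\phi)$.
\item If the class of $X$ lies in $\CS$, then every constituent of $X\rtimes T_N$ has the form $L_N(\phi')$. Indeed, by (L1) its parameter is $\phi_N+\phi'$, where $\phi'$ has even tempered multiplicities. These are $\ge-1$, hence $\ge0$.
\end{itemize}

\begin{proposition}\label{p:N}
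For all large $N$, of either parity, $L_N(\phi)=P_\phi T_N$.
\end{proposition}

\begin{proof}
For one parity this is \eqref{eq:prod}. We work with $O(n+N,n)$ and $K=O(n+N)\times O(n)$. All modules involved are subquotients of principal series which are trivial on $O(N)$. A $K$-type $\mu$ of such a series is labelled by a partition with at most $n$ rows and an $O(n)$-type. By the first fundamental theorem of invariant theory, $U(\fg)^K$ is spanned by complete contractions $z$. Both kinds of labels are independent of $N$.

Fix $\mu$, and realize it in a tensor power of the standard representation. By Frobenius reciprocity, its multiplicity space in a principal series is a summand of the $O(N)$-invariants of this tensor power. For large $N$, these invariants have a basis of Brauer diagrams which is independent of $N$. In this basis the following hold.
\begin{itemize}
\item The projection to the multiplicity space is rational in $N$.
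\item Each $z$ acts by a matrix which is polynomial in $N$. This is because $N$ enters its Iwasawa projection only through closed loops and the $\rho$-shift.
\item The rank one intertwining operators, suitably scaled, are rational in $N$ and in the inducing parameters. They are functions of the Casimir operators of subgroups $O(2)$ and $O(N+1)$, and their eigenvalues are products of linear fractions.
\end{itemize}

The standard modules, and $L_N(\phi)$, are images of limits of products of rank one operators. We normalize such a product on a lowest $K$-type, whose label is independent of $N$. It follows that the trace of $z$ on the $\mu$-multiplicity space of $L_N(\phi)-P_\phi T_N$ is a rational function of $N$ for $N\ge N(\mu)$. The bound $N(\mu)$ does not depend on $z$. This function vanishes for infinitely many $N$, so it vanishes identically.

Finally, $L_N(\phi)-P_\phi T_N$ is a combination of the $L_N(\phi')$, where $\phi'$ runs over the finitely many bad parameters with the infinitesimal character of $\phi$. Let $\mu$ run over their lowest $K$-types. The characters of inequivalent simple $U(\fg)^K$-modules are linearly independent, so the combination is zero.
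\end{proof}

We call $P_\phi$ \emph{thin} if all of its monomials satisfy $m_v\ge-1$ for all $v$.

\begin{corollary}\label{c:bad}
Let $\phi$ be a bad parameter, and let $\pi_0$ be irreducible of good parity.
\begin{enumerate}
\item $P_\phi$ is a nonnegative combination of monomials. It equals $M_\phi$ if all $m_v\ge0$.
\item $P_\phi$ is thin if and only if $\phi$ satisfies {\rm(a)} and {\rm(b)}. In that case it is the sum of the monomials obtained from $M_\phi$ by flips, each taken once.
\item If $v$ is bad and $P_\phi\pi_0$ is $v$-scalar, then all monomials of $P_\phi$ have $m_v\ge0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $N$ of the parity for which $\CV$ is good. Part (1) follows from Proposition \ref{p:N} and the discussion before it.

The states of $L_N(\phi)$ are the products $M\sigma$, where $M$ is a monomial of $P_\phi$ and $\sigma$ is a state of $T_N$. A flip in our range changes only $M$, and any other flip changes only $\sigma$. So (2) follows from Theorem \ref{thm:equiv}, Proposition \ref{p:expand}(1), and Lemmas \ref{l:greedy} and \ref{l:dense}.

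For (3), note that $S(v)\rtimes\pi_0$ is irreducible by (1) and \eqref{eq:prod}. So $\pi_0$ is $v$-scalar. By Lemma \ref{l:scalar}(1), the factor $c(S(v),M)$ is then the same for all monomials $M$ of $S(\tau)P_\phi$. This factor is computed in a general linear group. Hence all constituents of $S(\tau)\rtimes L_N(\phi)$ have the same $v$-symbol, and Corollary \ref{c:scalar} applies.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:good} and \ref{thm:dirac}}

We keep the notation of Section 5. We use the following standard fact (\cite{SV}, \cite{GI}): induction from an irreducible representation is irreducible if no root of the nilradical is integral. In particular, let $U=S(\tau)$, where $\tau$ consists of vertices of one type, and let $\pi$ be irreducible and half-integral. Then $U_s\rtimes\pi$ is irreducible for real $s\notin\frac12\bZ$.

Let $\pi_0$ be a member of an Arthur packet of good parity. Call a good vertex \emph{frozen} for $\pi_0$ if it satisfies the conditions of Corollary \ref{c:frozen}.

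\subsection{Monomials}

\begin{lemma}\label{l:mono}
Suppose that all $m_v\ge0$. Then $M_\phi\pi_0$ is unitary if and only if every $w\in O(\phi)$ is frozen.
\end{lemma}

\begin{proof}
Put $U=\prod_{w\in O(\phi)}S(w)$. By Corollary \ref{c:bad}(1), $M_\phi\pi_0$ is irreducible. So it is unitary if and only if $U_{1/2}\rtimes\pi_0$ is. The family $U_s\rtimes\pi_0$ is irreducible for $0<s\le\frac12$. By Lemma \ref{l:scalar}(3), it is unitary if and only if $\pi_0$ is $U$-scalar.

If all $w\in O(\phi)$ are frozen, then $\pi_0$ is $U$-scalar by Lemma \ref{l:scalar}(2). Conversely, suppose that $\pi_0$ is $U$-scalar. By Lemma \ref{l:scalar} and (A2), $\prod_{w\in O(\phi)}\ep(w)$ is constant on the states $(\psi,\ep)$ of $\pi_0$. So no flip can take place at any of these vertices.
\end{proof}

\subsection{The sign of a flip}

\begin{lemma}\label{l:one}
Let $v$ be a bad vertex whose neighbors are all frozen for $\pi_0$. Then $x'_v\pi_0$ is irreducible. It is unitary if and only if $v$ is a wall for $\pi_0$.
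\end{lemma}

\begin{proof}
By \eqref{eq:ex}, $x'_v$ is the sum of two monomials related by the flip at $v$. So $x'_v\pi_0$ is irreducible by Corollary \ref{c:bad}(2).

By Corollary \ref{c:frozen}(2), $v$ is a wall for all states of $\pi_0$ or for none. Put $y=S(v)_{1/2}$. The family $S(v)_s\rtimes\pi_0$ is irreducible for $s\in[0,1]$, except possibly at $s=\frac12$. So the constituents $Z$ of $y\pi_0$ are unitary, and they lie in Arthur packets. By \eqref{eq:y}, the neighbors of $v$ are frozen for each $Z$, and $v$ is a wall for $Z$ exactly when it is open for $\pi_0$.

If $v$ is open for $\pi_0$, then $y\pi_0$ is reducible. Indeed, it has two states whose flat parameters differ by $2(H_v-V_v)$, and by \eqref{eq:flat} these cannot come from one packet. Also, $y^2\pi_0=S(V_v)\pi_0+S(H_v)\pi_0$ has length two.

Suppose that $v$ is a wall for $\pi_0$. Then each $yZ$ is reducible by the previous paragraph, so $y\pi_0$ is irreducible. The complementary series therefore extends to $s=1$, and $x'_v\pi_0$ is unitary.

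Suppose that $v$ is open for $\pi_0$, and take any $Z$. By the case just treated, $x'_vZ$ is unitary, and $yZ$ is $S(V_v)\pi_0$ or $S(H_v)\pi_0$. By Corollary \ref{c:bad}(3), $x'_vZ$ is not $v$-scalar. So the family $S(v)_s\rtimes x'_vZ$, which is irreducible for $0<s\le\frac12$, is not unitary. At $s=\frac12$ it is unitarily induced from $x'_v\pi_0$. Hence $x'_v\pi_0$ is not unitary.
\end{proof}

\begin{lemma}\label{l:two}
Let $M$ and $M'$ be monomials related by the flip at $v$, with all exponents other than $m_v$ nonnegative. Suppose that $w$ is frozen whenever $y_w$ occurs in $M$ or $M'$. Then $(M+M')\pi_0$ is irreducible. It is unitary if and only if $v$ is a wall for $\pi_0$.
\end{lemma}

\begin{proof}
In one of the two monomials, $v^\up$ is open. Its parameter $\phi$ is actual and satisfies (a). It also satisfies (b): take $I=\{v^\dn\}$ if $v^\dn$ is a wall, and $I=\emptyset$ otherwise. To see this in the first case, note that the move at $v^\dn$ lowers only the coefficients of the vertices $u$ diagonally below $v$. Each of these has $\phi(u)\ge1$, because $m_u$ is nonnegative in both monomials. No other flip is possible, so $M+M'=P_\phi$ by Corollary \ref{c:bad}(2). This proves irreducibility.

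Multiplication by $x_u$ with $u\ne v$ gives another such pair, and does not affect unitarity. So unitarity depends only on the set of factors $y_w$ in $M$.

Let $w$ be frozen, and suppose that $\pi=(M+M')\pi_0$ is unitary. Then $S(w)\rtimes\pi$ is irreducible by \eqref{eq:prod}. So all constituents of $y_w\pi$ are unitary, being ends of a complementary series. By Corollary \ref{c:bad}(2), one of them comes from a pair as in the lemma, in which the factor $y_w$ has been added to $M$ or removed from it.

Hence all such pairs give unitary representations, or none does. All neighbors of $v$ are frozen, since each occurs in $M$ or $M'$. So $x'_v$ is one of the pairs, and Lemma \ref{l:one} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Write $\pi=P\pi_0$, where $P=P_{\phi_{bad}}$. Let $\tau$ be a large sum of bad vertices.

Suppose that $\pi$ is unitary. By Lemma \ref{l:scalar}(3) and Corollary \ref{c:bad}(3), $P$ is thin. For a monomial $M$ of $S(\tau)P$, the representation $M\pi_0$ is unitary. Let $w$ be good, and let $A$ be a constituent of $S(w)\rtimes\pi_0$. Then $MA$ is a constituent of $S(w)\rtimes M\pi_0$, so it is $w$-scalar. By Lemma \ref{l:scalar}(1), $A$ is $w$-scalar too. Thus $\pi_0$ satisfies Theorem \ref{thm:equiv}(ii). So (a) and (b) hold for both parities.

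From now on, assume (a) and (b). Then $\pi_0$ lies in an Arthur packet, and $P$ is the sum of one class of monomials under flips. The module $S(\tau)\rtimes\pi$ carries a nondegenerate Hermitian form. Its constituents $S(\tau)M\pi_0$ are distinct and Hermitian, so it is their orthogonal sum.

Hence $\pi$ is unitary if and only if all summands are definite with the same sign. By Lemma \ref{l:mono} and Corollary \ref{c:frozen}, they are all definite if and only if (d) holds.

Assume (d), and let $M,M'$ be monomials of $P$ related by a flip at $v$. Let $\tau'$ be $\tau$ with the vertex $v$ omitted. The module $S(\tau')\rtimes\pi$ is also an orthogonal sum of irreducible ones, and one of its summands is $S(\tau')(M+M')\pi_0$. The signs attached to $M$ and $M'$ agree if and only if this summand is unitary. By Lemma \ref{l:two}, this means that $v$ is a wall for $\pi_0$. Since flips connect all monomials of $P$, all signs agree if and only if (c) holds. \qed

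\subsection{Proof of Theorem \ref{thm:good}}
The first assertion is part of Theorem \ref{thm:equiv}. The description of the packets follows from Propositions \ref{p:expand}(1) and \ref{p:unique}.

Let $\pi$ be unitary with real infinitesimal character. Group the coordinates by their classes modulo $\bZ$ and sign. This gives
$$\pi=(X_1)_{t_1}\times\dots\times(X_r)_{t_r}\rtimes\pi_1,\qquad 0<t_1<\dots<t_r<\tfrac12,$$
where each $X_i$ is irreducible with infinitesimal character of bad parity, and $\pi_1$ is half-integral.

Replace the $t_i$ by $ct_i$, with $0<c\le1$. No root of the nilradical is integral, so the representation stays irreducible and unitary. Its constituents at $c=0$ are unitary and half-integral. By \eqref{eq:prod}, they have the same good part as $\pi$. By the proof of Theorem \ref{thm:main}, this good part lies in an Arthur packet. \qed

\subsection{Proof of Theorem \ref{thm:dirac}}
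By \cite{HP}, a Dirac series representation has infinitesimal character $\gamma+\rho_c$, where $\gamma$ is the sum of a weight of $K$ and a weight of the spin module. So the infinitesimal character lies in $\rho_\fg+\bZ^n$. The representation is therefore a summand of the restriction of an irreducible unitary representation of $G$ of good parity. By Theorem \ref{thm:good}, the latter lies in some $\Pi_\psi$.

Write $\psi=\psi_u+\sum_i(D_{a_i},b_i)$, where $\psi_u$ is supported in the columns $\one$ and $\sgn$. By \cite{MR1} and \cite{MR2}, the members of $\Pi_\psi$ are the constituents of modules cohomologically induced in the weakly fair range from subgroups $\prod_iU(p_i,q_i)\times G'$, with $p_i+q_i=b_i$. The inducing representations are unitary characters tensored with members of a unipotent Arthur packet of $G'$. Restricting to the identity component completes the proof. \qed

\appendix
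\section{Some examples}

\subsection{} The trivial representation of $SO(4,1)$ has $\phi=(\one,4)-(\one,2)+(D_1,1)$ and $\eta(D_1)=-1$. The vertex $(\one,3)$ is open, and $(\one,1)$ is a wall. So (a) holds, and $I=\{(\one,1)\}$ gives the Arthur parameter $\psi=(\one,4)$.

\subsection{} The three-dimensional representations of $SO(2,1)$ have $\phi=(\rho,4)-(\rho,2)$, with $\rho=\one$ or $\sgn$. Choose $\eta(D_1)=1$. Then $(\rho,3)$ is a wall, so (a) fails.

\subsection{} The principal series of $SL(2,\bR)$ induced from $\rho|\cdot|^{1/2}$ has $\phi=(\one,1)+(\rho,2)$ and $O=\{(\rho,1)\}$. The vertex $(\sgn,1)$ can be flipped, and $(\one,1)$ cannot. So (d) holds only for $\rho=\one$, which is the spherical complementary series.

\subsection{} The spherical representation of $SO(5,2)$ with continuous parameter $(1,\frac12)$ has
$$\phi=(D_1,1)+(\one,2)+(\one,3)-(\one,1),\qquad\eta(D_1)=-1.$$
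Here $O=\{(\one,2),(D_1,1)\}$, and (a), (b), (d) hold. The bad vertex $(\one,1)$ lies in $R$ and is open. So (c) fails, and the representation is not unitary.

\begin{thebibliography}{AGIKMS}

\bibitem[A]{A} J.~Arthur, {\it The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloquium Publications \textbf{61}, 2013.

\bibitem[ABV]{ABV} J.~Adams, D.~Barbasch, D.~Vogan, {\it The Langlands classification and irreducible characters for real reductive groups}, Progr. Math. \textbf{104}, 1992.

\bibitem[AGIKMS]{AGIKMS} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez, S.~W.~Shin, {\it Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

\bibitem[ALTV]{ALTV} J.~Adams, M.~van Leeuwen, P.~Trapa, D.~Vogan, {\it Unitary representations of real reductive groups}, Ast\'erisque \textbf{417} (2020).

\bibitem[AM]{AM} H.~Atobe, A.~M\'inguez, {\it Unitary dual of $p$-adic split $\mathrm{SO}_{2n+1}$ and $\mathrm{Sp}_{2n}$: the good parity case (and slightly beyond)}, arXiv:2505.09991.

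\bibitem[At]{At} H.~Atobe, {\it The set of local $A$-packets which contain a given representation}, J. Reine Angew. Math. \textbf{804} (2023).

\bibitem[B]{B} D.~Barbasch, {\it The unitary spherical spectrum for split classical groups}, J. Inst. Math. Jussieu \textbf{9} (2010), 265--356.

\bibitem[BC]{BC} D.~Barbasch, D.~Ciubotaru, {\it Unitary Hecke algebra modules with nonzero Dirac cohomology}, arXiv:1109.5064.

\bibitem[BDW]{BDW} D.~Barbasch, C.-P.~Dong, K.~D.~Wong, {\it Dirac series for complex classical Lie groups: a multiplicity-one theorem}, Adv. Math. \textbf{403} (2022).

\bibitem[BP]{BP} D.~Barbasch, P.~Pand\v zi\'c, {\it Dirac cohomology and unipotent representations of complex groups}, Contemp. Math. \textbf{546} (2011), 1--22.

\bibitem[BR]{BR} A.~I.~Badulescu, D.~Renard, {\it Unitary dual of $GL(n)$ at archimedean places and global Jacquet--Langlands correspondence}, Compos. Math. \textbf{146} (2010), 1115--1164.

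\bibitem[BW]{BW} A.~Borel, N.~Wallach, {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, AMS, 2000.

\bibitem[FZ]{FZ} S.~Fomin, A.~Zelevinsky, {\it The Laurent phenomenon}, Adv. in Appl. Math. \textbf{28} (2002), 119--144.

\bibitem[GI]{GI} W.~T.~Gan, A.~Ichino, {\it On the irreducibility of some induced representations of real reductive Lie groups}, Tunis. J. Math. \textbf{1} (2019), 73--107.

\bibitem[HP]{HP} J.-S.~Huang, P.~Pand\v zi\'c, {\it Dirac cohomology, unitary representations and a proof of a conjecture of Vogan}, J. Amer. Math. Soc. \textbf{15} (2002), 185--202.

\bibitem[HS]{HS} H.~Hecht, W.~Schmid, {\it Characters, asymptotics and $\mathfrak n$-homology of Harish-Chandra modules}, Acta Math. \textbf{151} (1983), 49--151.

\bibitem[KP]{KP} R.~Kenyon, R.~Pemantle, {\it Principal minors and rhombus tilings}, J. Phys. A \textbf{47} (2014).

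\bibitem[KV]{KV} A.~Knapp, D.~Vogan, {\it Cohomological induction and unitary representations}, Princeton University Press, 1995.

\bibitem[LMT]{LMT} E.~Lapid, G.~Mui\'c, M.~Tadi\'c, {\it On the generic unitary dual of quasisplit classical groups}, Int. Math. Res. Not. (2004), 1335--1354.

\bibitem[Lo]{Lo} C.-H.~Lo, {\it On unitary representations of $p$-adic $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n+1}$ of purely bad parity}, arXiv:2610.41742.

\bibitem[MR1]{MR1} C.~M\oe glin, D.~Renard, {\it Sur les paquets d'Arthur des groupes classiques r\'eels}, J. Eur. Math. Soc. \textbf{22} (2020), 1827--1892.

\bibitem[MR2]{MR2} C.~M\oe glin, D.~Renard, {\it Sur les paquets d'Arthur aux places r\'eelles, translation}, in Geometric aspects of the trace formula, Simons Symposia, Springer, 2018.

\bibitem[MW]{MW} C.~M\oe glin, J.-L.~Waldspurger, {\it Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989), 605--674.

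\bibitem[Ol]{Ol} G.~Olshanski, {\it Unitary representations of infinite-dimensional pairs $(G,K)$ and the formalism of R.~Howe}, in Representation of Lie groups and related topics, Gordon and Breach, 1990.

\bibitem[Sa]{Sa} S.~Salamanca-Riba, {\it On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case}, Duke Math. J. \textbf{96} (1999), 521--546.

\bibitem[Sh]{Sh} D.~Shelstad, {\it Tempered endoscopy for real groups III: inversion of transfer and $L$-packet structure}, Represent. Theory \textbf{12} (2008), 369--402.

\bibitem[SV]{SV} B.~Speh, D.~Vogan, {\it Reducibility of generalized principal series representations}, Acta Math. \textbf{145} (1980), 227--299.

\bibitem[V]{V} D.~Vogan, {\it Unitarizability of certain series of representations}, Ann. of Math. \textbf{120} (1984), 141--187.

\bibitem[VZ]{VZ} D.~Vogan, G.~Zuckerman, {\it Unitary representations with non-zero cohomology}, Compositio Math. \textbf{53} (1984), 51--90.

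\end{thebibliography}
\end{document}
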